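\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assertion}{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Li}{\mathcal L}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title[The Zakeri curve for all irrationals]{On the Zakeri curve of cubic polynomials for an arbitrary irrational rotation number}
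\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider cubic polynomials with marked critical points and a fixed point of multiplier $e^{2\pi i\theta}$. For $\theta$ of bounded type, Zakeri showed that those having both critical points on the boundary of the Siegel disk form a Jordan curve. We remove the arithmetic condition. For every irrational $\theta$, including those for which there is no Siegel disk, the parameters at which both critical points are active form a Jordan curve. This curve is parametrized by the relative angle of the critical points, continuously in $\theta$. In particular, a limit of Zakeri's polynomials with irrational rotation number is determined by two angles. For every Brjuno number $\theta$, the Laplacian of minus the logarithm of the conformal radius is the image of the Lebesgue measure by this parametrization. The proof starts from the a priori bounds of Dudko, Luo and Zhang.
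\end{abstract}

\maketitle
\tableofcontents

\section*{Structure of the document}

Section~\ref{sec:norm} introduces the family and the notation.

Section~\ref{sec:slices} recalls what is known about neutral slices and states the results. The main one is Theorem~\ref{thm:main}: the Zakeri curve exists for all irrational rotation numbers. We reduce it to two propositions about limits of polynomials of bounded type.

Section~\ref{sec:outer} looks at a Siegel disk from the outside. We show that the circle homeomorphism induced there has the geometry of a critical circle map, with constants independent of the rotation number.

Section~\ref{sec:compare} compares two polynomials whose angles are close, by a quasiconformal map of universally bounded dilatation.

Section~\ref{sec:limits} passes to the limit and proves the two propositions.

Section~\ref{sec:measure} computes the measure attached to the conformal radius, for all Brjuno numbers.

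\section{Normalisations}\label{sec:norm}

Let $\T=\R/\Z$. For an irrational $\theta\in(0,1)$ and $c\in\C^*$ we set $\lambda=e^{2\pi i\theta}$ and, as in \cite{Zak,Che},
\[P_{\theta,c}(z)=\lambda z\Big(1-\frac{1+1/c}{2}\,z+\frac{z^2}{3c}\Big).\]
We write $P$ when the parameters are clear. The critical points are $1$ and $c$. The critical values $v_1=P(1)$ and $v_2=P(c)$ differ by $\lambda(c-1)^3/6c$. The family extends to $c=\infty$ by $Q_\theta(z)=\lambda z(1-z/2)$, and the critical points are exchanged by
\begin{equation}\label{eq:sym}
c^{-1}P_{\theta,c}(cz)=P_{\theta,1/c}(z).
\end{equation}
If both critical orbits are bounded then $1/40\leq|c|\leq40$, see \cite[Section~6]{Che}, and the filled Julia set lies in a disk that depends neither on $\theta$ nor on $c$.

For fixed $\theta$, the critical point $1$ is \emph{passive} at $c_0$ if the functions $c\mapsto P_{\theta,c}^k(1)$ form a normal family near $c_0$, and \emph{active} otherwise. The same words apply to the critical point $c$.

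Let $p_j/q_j$ be the convergents of $\theta$, with $q_{-1}=0$ and $q_0=1$, and let $\beta_j=|q_j\theta-p_j|$, so that $\beta_{-1}=1$. We have $\beta_j>2\beta_{j+2}$, and
\begin{equation}\label{eq:gaps}
\text{the gaps of }\{i\theta\,;\,0\leq i<q_{j+1}\}+\Z\text{ have lengths in }[\beta_j,2\beta_j].
\end{equation}
We call $\theta$ \emph{noble} if its partial quotients are eventually equal to $1$.

The symbols $\lesssim$ and $\asymp$, and the words \emph{bounded} and \emph{uniformly}, refer to universal constants. When a hypothesis involves a constant $C$, they may depend on $C$. The letter $\alpha$ denotes a positive universal constant, which may decrease from one line to the next.

\section{Neutral slices}\label{sec:slices}

\subsection{Introduction}

The following is proved in \cite{Zak}. For its last sentence see also \cite[Section~3]{FS}.

\begin{theorem}[Zakeri]\label{thm:Zak}
Let $\theta$ have bounded type. The Siegel disk $\Delta$ of $P_{\theta,c}$ is a quasidisk. The parameters for which $\partial\Delta$ contains both critical points form a Jordan curve surrounding $0$. Outside this curve, $1\in\partial\Delta$ and $c\notin\ov\Delta$. On the curve, write $c=\psi(e^{2\pi it})$, where $\psi:\ov\D\to\ov\Delta$ is the conformal map fixing $0$ and $1$. Then $c\mapsto t$ is a homeomorphism onto $\T$.
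\end{theorem}

We denote its inverse by $t\mapsto\gamma(\theta,t)$. Note that $\gamma(\theta,0)=1$, that $\gamma(\theta,-t)=1/\gamma(\theta,t)$ by \eqref{eq:sym}, and that
\begin{equation}\label{eq:rel}
P_{\theta,c}^k(1)=c\quad\text{for }c=\gamma(\theta,k\theta),\ k\geq0.
\end{equation}

Chéritat \cite{Che} identified Zakeri's curve with the support of the Laplacian of $c\mapsto-\log r$, where $r$ is the conformal radius of $\Delta$. He also found its counterparts for attracting and parabolic multipliers. Fu and Su \cite{FS} proved that it is a quasicircle. Beyond bounded type, Zhang \cite{Zha} was able to use surgery when the partial quotients satisfy $\log a_n=O(\sqrt n)$. For a general irrational there may be no Siegel disk, so that even the angle $t$ has no obvious meaning.

Dudko, Luo and Zhang \cite{DLZ} define the Zakeri locus for all irrationals by taking the closure of the loci of bounded type. They obtain a priori bounds on it, extending the quadratic bounds of Dudko and Lyubich \cite{DL}, and with \cite{BCR} they deduce that the Brjuno condition is optimal for polynomials. We need the following part of their work.

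\begin{theorem}[Dudko, Luo and Zhang]\label{thm:DLZ}
There is a constant $K$ with the following property. If $\theta$ is noble and $c=\gamma(\theta,t)$, then $\ov\Delta$ is contained in a closed $K$-quasidisk whose boundary passes through both critical values.
\end{theorem}

This quasidisk is the pseudo-Siegel disk $\widehat Z^{-1}$ of \cite[Theorem~A]{DLZ}, which is uniformly quasiconformal and almost invariant under $P$. As in \cite{DL}, the fjords that are filled in to build it avoid the critical points and values, so that it can be pushed forward and pulled back univalently. The critical values therefore remain on its boundary. Our results depend on this recent preprint through Theorem~\ref{thm:DLZ} alone, and we use it once, in Lemma~\ref{lem:crit}.

\subsection{Statement}

For any irrational $\theta$, let
\[Z_\theta=\{c\in\C^*\,;\,\text{both critical points are active at }c\}.\]

\begin{theorem}\label{thm:main}
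The map $\gamma$ extends continuously to $((0,1)\setminus\Q)\times\T$. For every irrational $\theta$, the map $t\mapsto\gamma(\theta,t)$ is a homeomorphism from $\T$ to $Z_\theta$. The set $Z_\theta$ is thus a Jordan curve, and it separates $0$ from $\infty$.
\end{theorem}

It follows that, up to normalisation, $Z_\theta$ is the cubic Zakeri locus of \cite{DLZ}. The curve divides the slice according to the dynamics.

\begin{theorem}\label{thm:dyn}
Let $\theta$ be irrational.
\begin{enumerate}
\item If $c=\gamma(\theta,t)$, the postcritical set of $P_{\theta,c}$ in $\C$ is the boundary of a full continuum $H\ni0$, and it contains both critical points. The prime ends of $\widehat\C\setminus H$ can be parametrized by $\T$ so that $P$ acts by $s\mapsto s+\theta$, and the geodesics with angles $0$ and $t$ land at $1$ and $c$.
\item Over the component of $\widehat\C\setminus Z_\theta$ containing $\infty$, the closure of the orbit of $1$ moves holomorphically and does not contain $c$. It is therefore a quasiconformal copy of the postcritical set of $Q_\theta$. On the other component, the critical points exchange their roles.
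\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:mu}
Let $\theta$ be a Brjuno number and let $\mu_\theta$ be the Laplacian of $c\mapsto-\log r$. Then $\mu_\theta/2\pi$ is the image of the Lebesgue measure of $\T$ by $\gamma(\theta,\cdot)$. In particular its support is $Z_\theta$.
\end{theorem}

\begin{remark*}
We make no claim in higher degree. The argument below uses the fact that the slice has dimension one, which spares us any study of invariant line fields.
\end{remark*}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:dyn}}

For $\theta$ irrational and $t\in\T$, let $F(\theta,t)$ be the set of limits of $\gamma(\theta_\nu,t_\nu)$, where $(\theta_\nu,t_\nu)\to(\theta,t)$ and the $\theta_\nu$ are noble. This set is not empty, and $F$ has a closed graph. The next two statements are proved in Section~\ref{sec:limits}.

\begin{proposition}\label{prop:angle}
The description in Theorem~\ref{thm:dyn}\,(1) holds for all $c\in F(\theta,t)$. For fixed $\theta$ the sets $F(\theta,t)$ are pairwise disjoint, and $F(\theta,0)=\{1\}$.
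\end{proposition}

\begin{proposition}\label{prop:conj}
If $c,\tilde c\in F(\theta,t)$, there is a quasiconformal conjugacy from $P_{\theta,c}$ to $P_{\theta,\tilde c}$ that fixes $0$ and $1$ and sends $c$ to $\tilde c$.
\end{proposition}

\begin{assertion}
Each set $F(\theta,t)$ is a single point.
\end{assertion}

\begin{proof}
By \eqref{eq:rel}, $F(\theta,k\theta)$ contains a solution $c_k$ of $P^k_{\theta,c}(1)=c$. Hence $F(\theta,t)$ contains a limit $c_*$ of such parameters $c_k$, with $k\geq1$.

Let $\tilde c\in F(\theta,t)$ and let $\mu$ be the Beltrami coefficient of a conjugacy from $P_{\theta,c_*}$ to $P_{\theta,\tilde c}$ given by Proposition~\ref{prop:conj}. For $|s|<1/\|\mu\|_\infty$, conjugate $P_{\theta,c_*}$ by the quasiconformal map with coefficient $s\mu$ that fixes $0$ and $1$. The multiplier at $0$ is holomorphic in $s$ and has modulus one, so it is constant. We get polynomials $P_{\theta,c(s)}$, with $c(s)$ holomorphic, $c(0)=c_*$ and $c(1)=\tilde c$.

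If $c(s)$ is not constant, its image is a neighborhood of $c_*$ and contains some $c_k$. Conjugacies preserve the relation $P^k(1)=c$, which then holds on an open set. This is absurd, since $P^k_{\theta,c}(1)$ is a polynomial in $1/c$. So $\tilde c=c_*$.
\end{proof}

Call this point $\bar\gamma(\theta,t)$. The map $\bar\gamma$ is bounded and has a closed graph, so it is continuous. It equals $\gamma$ when $\theta$ is noble. By Proposition~\ref{prop:angle} it is injective in $t$. Its image $\Gamma_\theta$ is thus a Jordan curve. It is invariant under $c\mapsto1/c$ and surrounds $0$, being a uniform limit of curves with these properties.

\begin{lemma}\label{lem:active}
Let $\Gamma$ be $\Gamma_\theta$, or else the curve of Theorem~\ref{thm:Zak} if $\theta$ has bounded type. Let $E$ be the component of $\widehat\C\setminus\Gamma$ containing $\infty$. On $E$, the critical point $1$ is passive, and the closure of its orbit moves holomorphically and avoids $c$. At every point of $\Gamma$, it is active.
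\end{lemma}

\begin{proof}
Let $x_k(c)=P^k_{\theta,c}(1)$. For Zakeri's curve, $1\in\partial\Delta$ on $E$. So the $x_k$ are locally uniformly bounded on $E$, and the functions $x_k-x_l$ ($k\neq l$) and $x_k-c$ do not vanish there. The same holds for $\Gamma_\theta$ by Hurwitz's theorem. Indeed, every compact subset of $E$ is exterior to $\Gamma_{\theta'}$ for $\theta'$ noble and close to $\theta$, and none of these functions vanishes identically, as the critical orbit of $Q_\theta$ is infinite. Hurwitz's theorem also shows that no limit of the $x_k$ takes the value $c$ at the parameter $c$. With the $\lambda$-lemma, this gives the claims on $E$.

By \cite{Man}, the critical point of $Q_\theta$ is recurrent: $x_{n_j}(\infty)\to1$ for some $n_j\to\infty$. Hurwitz's theorem then gives $x_{n_j}\to1$ on $E$. Suppose that $1$ is passive on a disk $U$ centered on $\Gamma$. Then $x_{n_j}\to1$ on $U$ by Vitali's theorem.

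The disk $U$ contains a solution of $x_k(c)=c$ for some $k\geq1$. So $c\mapsto P'_{\theta,c}(x_k(c))$ has a zero in $U$, and it has none in $E$. This function is the limit of the divided differences of $P_{\theta,c}$ at the points $x_{n_j+k}(c)$ and $x_k(c)$. One of them therefore vanishes at some $c\in U$, and there $x_{n_j+k+1}=x_{k+1}$. For this parameter $1$ is preperiodic and recurrent, hence periodic. For nearby parameters it is recurrent and attracted to a cycle, hence periodic again, with the same period. So $x_p\equiv1$ for some $p\geq1$, a contradiction.
\end{proof}

By the lemma and \eqref{eq:sym} we have $\Gamma=Z_\theta$. For $\theta$ of bounded type, $\Gamma_\theta$ is therefore Zakeri's curve. The maps $\bar\gamma(\theta,\cdot)$ and $\gamma(\theta,\cdot)$ agree at $t=k\theta$ because of the relation $P^k(1)=c$, so they agree everywhere. This proves Theorems~\ref{thm:main} and~\ref{thm:dyn}.

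\section{The outer circle map}\label{sec:outer}

In this section $\theta$ is noble and $c=\gamma(\theta,t)$. Uniformizing the complement of an invariant continuum to get a circle map is an idea of Pérez-Marco \cite{PM}. Here the circle map has two singular points, where it need not be smooth or follow a power law.

\subsection{Generalities}

Let $\Omega=\C\setminus\ov\Delta$ and $\delta(z)=\dist(z,\Delta)$. Let $\Psi:\ov\HH\to\C\setminus\Delta$ be the universal covering with deck group $\Z$ and $\Psi(0)=1$. We take it antiholomorphic on $\HH$, so that $\R$ is wrapped counterclockwise. The \emph{height} of $\Psi(w)$ is $\Im w$. The diameter of $\Delta$ is $\asymp1$, so Koebe's theorem gives $\delta(\Psi(w))\asymp|\Psi'(w)|\Im w$ at bounded heights.

Define homeomorphisms $\xi$ and $g$ of $\R$ by
\[\Psi(\xi(s))=\psi(e^{2\pi is}),\qquad\xi(0)=0,\qquad g(\xi(s))=\xi(s+\theta).\]
Then $\Psi\circ g=P\circ\Psi$ on $\R$. We call $s$ the \emph{angle} of $\xi(s)$. The \emph{critical points} of $g$ are the points with angle in $\Z\cup(t+\Z)$. Let $V$ be the set of their images, and let $f=g^{-1}$.

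The map $P:P^{-1}(\Omega)\to\Omega$ is a covering and $P^{-1}(\Omega)\subset\Omega$. So for each component $I$ of $\R\setminus V$ there is a continuous map $G_I:\ov\HH\to\ov\HH$, holomorphic on $\HH$, with
\[P\circ\Psi\circ G_I=\Psi,\qquad G_I=f\text{ on }\ov I.\]
It extends across $I$ by reflection. It is injective on the disk with diameter $I$, since $|I|\leq1$. For $x\in I$, put $Y(x,y)=\Im G_I(x+iy)$.

Nevanlinna's representation provides $a\geq0$ and a positive measure $\rho$ on $\R\setminus I$ such that, for $x,x'\in I$,
\[\frac{Y(x,y)}{y}=a+\int\frac{d\rho(u)}{(u-x)^2+y^2},\qquad\frac{f(x')-f(x)}{x'-x}=a+\int\frac{d\rho(u)}{(u-x)(u-x')}.\]
The first formula gives
\begin{equation}\label{eq:pick1}
f'(x)\geq Y(x,y)/y\ \text{ for all }y>0,\qquad f'(x)\leq2Y(x,y)/y\ \text{ if }y\leq\dist(x,V).
\end{equation}
The second one and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pick2}
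g'(x)g'(x')\leq\Big(\frac{g(x')-g(x)}{x'-x}\Big)^2\quad\text{if $[x,x']$ contains no critical point.}
\end{equation}
Likewise $g$ has negative Schwarzian derivative away from its critical points, because $G_I$ is not a Möbius map.

\begin{definition}
A curve $\eta:(0,1]\to\Omega$ is \emph{regular with endpoint} $b\in\partial\Delta$ if
\begin{enumerate}
\item[(i)] the height of $\eta(1)$ is $\asymp1$;
\item[(ii)] the arcs $\eta([u/2,u])$ lift to arcs of bounded hyperbolic diameter in $\HH$;
\item[(iii)] $|\eta(u)-b|\lesssim(u/y)^\alpha\,\delta(\eta(y))$ whenever $0<u\leq y\leq1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reg}
Let $\eta$ be regular with endpoint $\Psi(x)$ and let $\sigma(u)$ be the height of $\eta(u)$. The lift of $\eta$ ending at $x$ is, at time $u$, at bounded hyperbolic distance from $x+i\sigma(u)$, and $\sigma(u)\lesssim(u/y)^\alpha\sigma(y)$ for $u\leq y$. The vertical ray $u\mapsto\Psi(x+iu)$ is regular. If $\eta_1$ is another regular curve with the same endpoint and $\delta(\eta_1(u))\asymp\delta(\eta(u))$, its height is $\asymp\sigma(u)$.
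\end{lemma}

\begin{proof}
The function $\log\min(\delta,1)$ is uniformly Lipschitz for the hyperbolic metric of the disk $\Omega\cup\{\infty\}$. By (ii) and (iii), $\tau\mapsto\eta(e^{-\tau})$ is thus a uniform quasigeodesic of this disk. By (i) and the Morse lemma, it stays at bounded distance from the geodesic that joins $\infty$ to $\Psi(x)$, and $\log\sigma$ is a quasi-isometric function of $\log u$. This gives the first two claims.

Points at bounded hyperbolic distance have comparable values of $\delta$, and their Euclidean distance is $\lesssim\delta$. So the vertical ray inherits (iii). Along this ray, (iii) shows that comparable values of $\delta$ occur only at comparable heights, whence the last claim.
\end{proof}

\subsection{Near the critical values}

\begin{lemma}\label{lem:crit}
Let $v\in V$ and let $G_-$, $G_+$ be the maps $G_I$ of the two intervals ending at $v$. The curves $\eta_\pm(u)=\Psi(G_\pm(v+iu))$ are regular, and so are the vertical rays at $v$ and $f(v)$. For $0<u\leq y\leq1$,
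\begin{gather}
\Im G_-(v+iy)\asymp\Im G_+(v+iy),\label{eq:sides}\\
(u/y)^{1-\alpha}\lesssim\frac{\Im G_\pm(v+iu)}{\Im G_\pm(v+iy)}\lesssim(u/y)^\alpha.\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
Let $v_*=\Psi(v)$, and let $c_*=\Psi(f(v))$ be the corresponding critical point of $P$. By Theorem~\ref{thm:DLZ} there is a $K$-quasiconformal map $\varphi$ of $\C$ with $\varphi(\ov\D)\supset\ov\Delta$ and $\varphi(1)=v_*$. Choose $u_0>0$ so that $|\varphi(1+u_0)-v_*|$ equals a fixed large constant. Since $\varphi$ is quasisymmetric, the curve $u\mapsto\varphi(1+u_0u)$ is regular. By Lemma~\ref{lem:reg}, so is the ray $w(u)=\Psi(v+iu)$.

The curves $\eta_\pm$ are lifts of $w$ by $P$ that end at $c_*$. They satisfy (ii) by the Schwarz lemma. They satisfy (i) because they are bounded and $\Im G_\pm(z)\geq\frac13\Im z$, as one sees by comparing the Green functions of $\Omega$ and $P^{-1}(\Omega)$.

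For (iii), write $P(c_*+z)=v_*+a_2z^2+a_3z^3$, where $|a_3|\asymp1$. Put $M(r)=|a_2|r^2+|a_3|r^3$ and $r_y=|\eta_\pm(y)-c_*|$. We claim that
\begin{equation}\label{eq:M}
M(r_y)\asymp|w(y)-v_*|.
\end{equation}
One inequality is clear. For the other, note that $\eta_\pm((0,y])$ meets both circles of radii $r_y$ and $r_y/4$ about $c_*$. On one of them, one of the two terms of $M$ is at least twice the other, so $|P-v_*|\gtrsim M(r_y)$ there. As $|w(u)-v_*|\lesssim|w(y)-v_*|$ for $u\leq y$, the claim follows.

By \eqref{eq:M} and the regularity of $w$, we have $r_u\lesssim(u/y)^{\alpha}r_y$. Moreover $P$ maps the disk of radius $\eps r_y$ about $\eta_\pm(y)$ within $O(\eps M(r_y))$ of $w(y)$, hence into $\Omega$ if $\eps$ is a small universal constant. Thus $\delta(\eta_\pm(y))\asymp r_y$, and (iii) holds. By \eqref{eq:M} the values of $r_y$ for the two curves are comparable. Lemma~\ref{lem:reg} now gives the regularity of the ray at $f(v)$, the estimate \eqref{eq:sides} and the upper bound in \eqref{eq:decay}. It also shows that the points $z_\pm=G_\pm(v+iy)$ are at hyperbolic distance at most some universal $R$.

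We have $z_+\neq z_-$. Otherwise $G_+=G_-$, and together with the inverse of $P|_{\ov\Delta}$ this would give a continuous branch of $P^{-1}$ near $v_*$ sending $v_*$ to the critical point $c_*$.

Let $B$ be the hyperbolic ball of radius $R+1$ about $z_+$, and suppose that $P\circ\Psi(B)\subset\Omega$. Then $G_+$ has a holomorphic right inverse $T:B\to\HH$ with $\Psi\circ T=P\circ\Psi$ and $T(z_+)=v+iy$. The point $T(z_-)$ is an integer translate of $v+iy$, at bounded distance from it by the Schwarz lemma. If $y$ is less than a universal $y_0$, this forces $T(z_-)=v+iy$, so $z_-=z_+$, which is false.

Hence for $y<y_0$ the map $G_+$ omits a point of $B$. Its hyperbolic derivative at $v+iy$ is therefore at most $1-\alpha$. The same holds for $G_-$. Integrating along the vertical gives the lower bound in \eqref{eq:decay}.
\end{proof}

\begin{proposition}\label{prop:g}
Let $J\subset\R$ be an interval.
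\begin{enumerate}
\item[(a)] For every non-critical $x\in J$, we have $g'(x)\lesssim|g(J)|/|J|$.
\item[(b)] If $|J|\leq1$ and $J'\subset J$ have the same left endpoint, which is critical, then
$|g(J')|/|g(J)|\lesssim(|J'|/|J|)^{1+\alpha}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I$ be an interval of length $y\leq1$ and let $x\in I\setminus V$. By Harnack's inequality and \eqref{eq:sides}, $Y(x',y)\asymp Y(x,y)$ whenever $|x'-x|\leq2y$. We claim that
\begin{equation}\label{eq:len}
|f(I)|\asymp Y(x,y).
\end{equation}
The lower bound follows by integrating the first inequality of \eqref{eq:pick1}. For the upper bound, let $x'\in I$ and $d=\min(y,\dist(x',V))$. If $d<y$, apply Harnack's inequality and \eqref{eq:decay} at the point of $V$ closest to $x'$. In all cases we get
\[f'(x')\leq2Y(x',d)/d\lesssim(d/y)^{\alpha}\,Y(x,y)/d.\]
The integral of the right side over $x'\in I$ is $\lesssim Y(x,y)$, which proves \eqref{eq:len}.

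Now \eqref{eq:pick1} and \eqref{eq:len} give $f'(x)\gtrsim|f(I)|/|I|$. This is (a) for $|J|\leq1$, and longer intervals follow by periodicity. Part (b) follows from \eqref{eq:len} and the lower bound in \eqref{eq:decay}.
\end{proof}

\subsection{Real bounds}

We now adapt the arguments of Herman, Świątek and Yoccoz for critical circle maps \cite{Her,Swi,dFdM}. For smooth maps with several critical points, see \cite{EdF}. We use the following lemma, proved in \cite[Appendix~B]{dFdM}.

\begin{lemma}[Yoccoz]\label{lem:Yoc}
Let $J_1,\dots,J_{\ell+1}$ be consecutive intervals and let $J=J_1\cup\dots\cup J_\ell$. Suppose that a diffeomorphism with negative Schwarzian derivative on $J$ maps each $J_i$ onto $J_{i+1}$. If $|J_1|$ and $|J_\ell|$ are at least $|J|/C$, then $|J_i|\asymp|J|/\min(i,\ell+1-i)^2$.
\end{lemma}

For $j\geq-1$, let $\mathcal C_j=\{-i\theta,\ t-i\theta\,;\,0\leq i<q_{j+1}\}+\Z$ be the set of angles of the critical points of $g^{q_{j+1}}$. Put
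\[m_j(s)=\xi(s+\beta_j)-\xi(s),\qquad d_j(s)=1+\dist(s,\mathcal C_j)/\beta_{j+1}.\]
The \emph{angular length} of an interval $\xi(A)$ is $|A|$.

\begin{proposition}\label{prop:real}
For all $j\geq-1$:
\begin{enumerate}
\item[(a)] $m_j(s)\asymp m_j(s')$ if $|s-s'|\leq C\beta_j$;
\item[(b)] if $0\leq k\leq q_{j+1}$ and $J$ has angular length at most $C\beta_j$, then $\sup_J(g^k)'\lesssim|g^k(J)|/|J|$, and $g^k$ is uniformly quasisymmetric on $J$;
\item[(c)] $m_{j+1}(s)\asymp m_j(s)/d_j(s)^2$;
\item[(d)] $m_{j+2}(s)\leq(1-\alpha)\,m_j(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\beta=\beta_j$, $m=m_j$ and $q=q_{j+1}$. Let $T$ have angular length at most $C\beta$, and let $k\leq10q$. By \eqref{eq:gaps}, only a bounded number of the intervals $g^i(T)$, $i<k$, contain a critical point. We apply Proposition~\ref{prop:g}\,(a) to these and \eqref{eq:pick2} to the others. This yields
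\begin{equation}\label{eq:inf}
\frac{(g^k)'(x)\,(g^k)'(y)}{(g^k(x)-g^k(y))^2}\lesssim\frac1{(x-y)^2}\qquad(x,y\in T).
\end{equation}
If $T$ is the union of three consecutive intervals $L,M,R$, let
\[\Li(L,R)=\iint_{L\times R}\frac{dx\,dy}{(x-y)^2}=\log\Big(1+\frac{|L||R|}{|M||T|}\Big).\]
Then \eqref{eq:inf} gives
\begin{equation}\label{eq:Li}
\Li(g^k(L),g^k(R))\lesssim\Li(L,R).
\end{equation}

(a) We may assume $j\geq0$, since $m_{-1}=1$. Let $s_0$ minimize $m$. Take $M=\xi([s_0,s_0+\beta])$ and its two neighbors $L,R$ of angular length $\beta$. Then $\Li(L,R)\geq\log\frac43$. Pulling back with \eqref{eq:Li}, we get $m(s)\lesssim m(s\pm\beta)$ for all $s=s_0-k\theta$ with $0\leq k\leq10q$.

Modulo $1$ we have $\beta=\pm q_j\theta$. So if $4q\leq k<5q$, the nine numbers $m(s+i\beta)$, $|i|\leq4$, are comparable. By \eqref{eq:gaps}, such points $s$ meet every interval of length $2\beta$ modulo $1$. It follows that any two overlapping intervals of angular length $2\beta$ have comparable lengths.

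It remains to show that an interval $M$ of angular length $\beta$ is not much shorter than its neighbors $L,R$ of angular length $2\beta$. Let $L',M',R'$ be their preimages under $g^{q_j}-p_j$. The union $M\cup M'$ is an interval of angular length $2\beta$. So either $|M|\gtrsim|L|$, or $|M'|\gtrsim|L|\asymp|L'|$. In the second case $\Li(L',R')\lesssim1$. Then $\Li(L,R)\lesssim1$ by \eqref{eq:Li}, and $|M|\gtrsim|L|$ again.

(b) Let $x<y$ be in $J$, and let $y'$ be the point at angular distance $(C+1)\beta$ to the right of $x$. Integrate \eqref{eq:inf} in the second variable over $[y,y']$:
\[(g^k)'(x)\Big(\frac1{g^k(y)-g^k(x)}-\frac1{g^k(y')-g^k(x)}\Big)\lesssim\frac1{y-x}.\]
By (a), the bracket is comparable to its first term. So $(g^k)'(x)\lesssim|g^k([x,y])|/(y-x)$. The same holds to the left of $x$, and this gives the first claim. It shows that removing a small definite proportion of a subinterval of $J$ removes at most half of its image. Iterating this gives quasisymmetry.

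(c) Let $\varrho=m_{j+1}/m_j$. By (b), $\varrho(s+k\theta)\lesssim\varrho(s)$ for $0\leq k\leq q$. By (a), $\varrho(s+q\theta)\asymp\varrho(s)$. If $s\in\mathcal C_j$, then $s+i\theta$ is a critical angle for some $i<q$, and Proposition~\ref{prop:g}\,(b) gives
\[\varrho(s)\asymp\varrho(s+q\theta)\lesssim\varrho(s+(i+1)\theta)\lesssim\varrho(s+i\theta)^{1+\alpha}\lesssim\varrho(s)^{1+\alpha}.\]
So $\varrho\asymp1$ on $\mathcal C_j$. By (a), this proves (c) wherever $d_j\leq10$.

A longer gap of $\mathcal C_j$ has length at most $2\beta$. Inside it, take a maximal chain of consecutive closed intervals of length $\beta_{j+1}$. The map $g^q-p_{j+1}$ has negative Schwarzian derivative on the image of the gap by $\xi$, and it shifts the images of these intervals by one step. The first and last images have length $\asymp m$, and their total length is $\lesssim m$. Lemma~\ref{lem:Yoc} and (a) complete the proof.

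(d) We have $m_j(s)\geq m_{j+2}(s)+m_{j+2}(s+\beta_{j+2})$, and the two terms are comparable by (a).
\end{proof}

As a first consequence, the critical orbits pass close to every part of the boundary.

\begin{lemma}\label{lem:dense}
For all $n$ and $s$, the point $z=\Psi(\xi(s)+im_n(s))$ is at distance $\lesssim\delta(z)$ from a point $P^i(1)$ or $P^i(c)$ with $1\leq i\leq q_{n+1}$.
\end{lemma}

\begin{proof}
Choose $0\leq k<q_{n+1}$ such that $s-k\theta$ is within $\beta_n$ of $\theta$ modulo $1$. The interval $\xi([s,s+\beta_n])$ contains a bounded number of critical values of $g^k$. So it contains an interval $I$ free of them with $|I|\asymp m_n(s)$. Composing the branches above, we extend $g^{-k}$ to a univalent map $G$ on the disk with diameter $I$, with $P^k\circ\Psi\circ G=\Psi$ on the upper half.

Let $w$ be the point at height $|I|/4$ above the middle of $I$. By Koebe's distortion theorem and Proposition~\ref{prop:real}\,(a),\,(b), the point $G(w)$ is at bounded hyperbolic distance from $\xi(\theta)+im_n(\theta)$ modulo $1$, and the hyperbolic derivative of $G$ at $w$ is $\asymp1$. Put $z'=\Psi(w)$ and $z''=\Psi(G(w))$. Then $|(P^k)'(z'')|\asymp\delta(z')/\delta(z'')$. Also $|z''-v_1|\lesssim\delta(z'')$, because the vertical ray at $\xi(\theta)$ is regular.

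Let $B$ be the disk of radius $R\delta(z')$ about $z'$. Suppose that it contains no critical value of $P^k$, and consider the branch of $P^{-k}$ on $B$ sending $z'$ to $z''$. By the one-quarter theorem, its image contains $v_1$ if $R$ is a large universal constant. Then $P^k(v_1)\in B$. In both cases $B$ contains one of the required points. Finally, $z'$ is at bounded hyperbolic distance from $z$.
\end{proof}

\section{About polynomials with nearby angles}\label{sec:compare}

Consider two polynomials $P$ and $\wt P$ as in Section~\ref{sec:outer}. The objects attached to the second one carry a tilde. Fix $n$ with $\beta_n\leq1/8$. We say that they are \emph{$n$-close} if, for all $j\leq n$, we have $\tilde q_{j+1}=q_{j+1}$ and the ratios $\tilde\beta_j/\beta_j$ and $\tilde d_j(s)/d_j(s)$ lie in $[1/2,2]$. For given $n$, this holds as soon as both pairs of angles are close enough to the same $(\theta,t)$ with $\theta$ irrational.

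Choose an integer $N$ with $2\beta_n\leq1/N\leq4\beta_n$. Let $\xi_n$ be the piecewise affine map that agrees with $\xi$ on $\frac1N\Z$. Let $\ell$ be the piecewise affine function whose value at $\xi(i/N)$ is $\xi((i+1)/N)-\xi(i/N)$. By Proposition~\ref{prop:real}\,(a), $\ell$ is uniformly Lipschitz, and $\ell(\xi_n(s))\asymp m_n(s)\asymp\xi_n'(s)/N$. So the map
\[S(x+iy)=x+i(y+\ell(x))\]
is uniformly quasiconformal. We define $\tilde\xi_n$ and $\wt S$ in the same way, with the same $N$.

\begin{proposition}\label{prop:compare}
Suppose that $P$ and $\wt P$ are $n$-close. Then $\chi_n=\tilde\xi_n\circ\xi_n^{-1}$ has a uniformly quasiconformal extension $\hat\chi_n$ to $\HH$, and there is a uniformly quasiconformal map $h$ of $\C$ with
\[h(0)=0,\qquad h\circ\Psi\circ S=\wt\Psi\circ\wt S\circ\hat\chi_n\ \text{ on }\HH.\]
\end{proposition}

We build $h$ separately on the two sides of the Jordan curve
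\[\zeta(s)=\Psi(S(\xi_n(s))),\qquad s\in\T.\]
Let $D\supset\ov\Delta$ be the domain it bounds. It plays the role of the pseudo-Siegel disk of level $n$ in \cite{DL}.

\subsection{Outside the curve}

\begin{lemma}\label{lem:out}
The map $\chi_n$ is uniformly quasisymmetric.
\end{lemma}

\begin{proof}
For $j\leq n$, let $\kappa_j=\tilde m_j/m_j$. By Proposition~\ref{prop:real}\,(a), $\kappa_j(s)\asymp\kappa_j(s')$ if $|s-s'|\leq C\beta_j$. By (c), $\kappa_{j+1}\asymp\kappa_j$ for $j<n$.

Let $A$ be an interval of length at most $2$ with endpoint $s$, and let $j=j(A)$ be the largest $j\leq n$ with $|A|\leq2\beta_j$. We claim that
\begin{equation}\label{eq:ratio}
|\tilde\xi_n(A)|\asymp\kappa_j(s)\,|\xi_n(A)|.
\end{equation}
If $j=n$, this follows from the size of the derivatives. If $j<n$, cut $A$ into intervals of length between $2\beta_{j+1}$ and $4\beta_{j+1}$. The images of such a piece by $\xi_n$ and $\tilde\xi_n$ have lengths comparable to the values of $m_{j+1}$ and $\tilde m_{j+1}$ on it. Their ratio is thus $\asymp\kappa_j(s)$, and \eqref{eq:ratio} follows by summing.

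We also have $|\xi_n(A)|\lesssim m_j(s)$, and $|\xi_n(A)|\gtrsim m_{j+1}(s)$ if $j<n$. Let $A$ and $B$ be adjacent at $s$, with $|\xi_n(A)|=|\xi_n(B)|\leq1$. These bounds and (d) show that $|j(A)-j(B)|$ is bounded. Hence $|\tilde\xi_n(A)|\asymp|\tilde\xi_n(B)|$ by \eqref{eq:ratio}. Larger scales follow by periodicity.
\end{proof}

We let $\hat\chi_n$ be the Beurling--Ahlfors extension of $\chi_n$. It commutes with $z\mapsto z+1$. The formula in Proposition~\ref{prop:compare} then defines a uniformly quasiconformal map from $\C\setminus D$ to $\C\setminus\wt D$, which sends $\zeta(s)$ to $\tilde\zeta(s)$.

\subsection{Inside the curve}

The inner geometry of $\Delta$ is of no direct help here, because $\Delta$ may be arbitrarily small compared to $D$. We use the dynamics to produce approximate symmetries of $D$.

\begin{lemma}\label{lem:rot}
For every $a\in\R$, there is a uniformly quasiconformal homeomorphism of $\ov D$ that fixes $0$ and sends each $\zeta(s)$ to $\zeta(s+a)$.
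\end{lemma}

\begin{proof}
By \eqref{eq:gaps} there are integers $0\leq k<q_{n+1}$ and $p$ with $|k\theta-p-a|\leq\beta_n$. On $\ov\Delta$ we take the map $P^k$. It remains to extend it to the collar $\ov D\setminus\Delta$.

The map $\Lambda(s+iu)=\xi_n(s)+iNu\,\ell(\xi_n(s))$ is uniformly quasiconformal on the strip $0\leq u\leq1/N$. Indeed, the entries of its Jacobian matrix are $\lesssim Nm_n(s)$ and the determinant is $\asymp(Nm_n(s))^2$. The composition $\Psi\circ\Lambda$ identifies the strip modulo $\Z$ with the collar. In this chart, the required boundary values are
\[f_0=\xi_n^{-1}\circ(g^k-p)\circ\xi_n\ \text{ at the bottom},\qquad f_1(s)=s+a\ \text{ at the top}.\]
The map $f_0$ is within $3/N$ of $f_1$. By Proposition~\ref{prop:real}\,(b), it is uniformly quasisymmetric on intervals of length $C/N$.

Send the strip to $\HH$ by $z\mapsto e^{\pi Nz}$. Up to a dilation, $f_0$ and $f_1$ become a homeomorphism of $\R$ that changes $|x|$ by a bounded factor and is uniformly quasisymmetric on the intervals $\pm[x,Cx]$. It is therefore uniformly quasisymmetric on $\R$. It commutes with $x\mapsto e^{\pi N}x$, and so does its Beurling--Ahlfors extension. This gives a uniformly quasiconformal self-map of the collar. It matches $P^k$ along the quasicircle $\partial\Delta$, which is removable.
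\end{proof}

The next step is Herman's remark that a group of uniformly quasisymmetric rotations has a quasisymmetric linearization.

\begin{lemma}\label{lem:in}
There is a uniformly quasiconformal map $\ov\D\to\ov D$ that fixes $0$ and sends $e^{2\pi is}$ to $\zeta(s)$.
\end{lemma}

\begin{proof}
Let $\omega(A)$ be the harmonic measure of $\zeta(A)$ in $D$, seen from $0$. Fix $u\in(0,1/2)$. The continuous function $s\mapsto\omega([s-u,s])-\omega([s,s+u])$ has mean zero, so it vanishes at some $s_0$. In a Riemann coordinate centered at $0$, the maps of Lemma~\ref{lem:rot} are uniformly quasisymmetric on the circle. Applying them to the two arcs at $s_0$, we get $\omega([s-u,s])\asymp\omega([s,s+u])$ for all $s$. So $\zeta$ is uniformly quasisymmetric in this coordinate, and it extends as required.
\end{proof}

Lemma~\ref{lem:in}, applied to $D$ and $\wt D$, gives a uniformly quasiconformal map $\ov D\to\ov{\wt D}$ that fixes $0$ and sends $\zeta(s)$ to $\tilde\zeta(s)$. It matches the outer map along a piecewise analytic curve. This proves Proposition~\ref{prop:compare}.

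\section{Limits of Siegel disks}\label{sec:limits}

\subsection{Generalities}\label{sub:gen}

Let $\theta$ be irrational and let $c\in F(\theta,t)$ be the limit of $\gamma(\theta_\nu,t_\nu)$. For fixed $j$ and large $\nu$, Proposition~\ref{prop:real}\,(c) bounds the function $m_j$ of the $\nu$-th polynomial from below, independently of $\nu$. By (d), these functions tend to $0$ uniformly as $j\to\infty$.

After extraction, $\xi_\nu$ therefore converges uniformly to a homeomorphism $\xi$, and $g_\nu$ to a homeomorphism $g$ with $g(\xi(s))=\xi(s+\theta)$. We may also assume that $\Psi_\nu$ converges on $\HH$ to a universal covering $\Psi$ of $\C\setminus H$, where $H$ is a full continuum containing $0$. We define the critical points of $g$ and the set $V$ as before. The maps $G_I$ form normal families and our estimates are uniform, so the following holds for $P=P_{\theta,c}$.
\begin{enumerate}
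\item[(L1)] For each component $I$ of $\R\setminus V$ there is a holomorphic $G_I:\HH\to\HH$ with $P\circ\Psi\circ G_I=\Psi$. It extends across $I$, where it equals $g^{-1}$ and has positive derivative.
\item[(L2)] At its critical points, the right derivative of $g$ vanishes.
\item[(L3)] The vertical rays with angles $0$, $t$, $\theta$, $t+\theta$ land at $1$, $c$, $v_1$, $v_2$. If $v$ is an endpoint of $I$, the curve $\Psi(G_I(v+iu))$ lands at the same point as the ray at $g^{-1}(v)$.
\item[(L4)] Every point $z=\Psi(\xi(s)+im_n(s))$ is at distance $\lesssim\dist(z,H)$ from the postcritical set.
\end{enumerate}

We recall two classical facts. First, the radial limits of $\Psi$ at non-critical points are dense in $\partial H$, since every open subset of $\partial H$ has positive harmonic measure. Second, by Lindelöf's theorem, a bounded holomorphic or antiholomorphic function on a half-disk has at most one limit along curves ending at the center.

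\subsection{Proof of Proposition~\ref{prop:angle}}

By (L1), $P$ maps radial limits at non-critical points into $\partial H$, so $P(\partial H)\subset\partial H$. By (L3), $\partial H$ contains both critical points, hence the postcritical set $X$.

Conversely, let $z_0\in\partial H$ and $\eps>0$. The closed curves $s\mapsto\Psi(\xi(s)+im_n(s))$ surround $H$ and their heights tend to $0$. So one of them passes within $\eps$ of $z_0$, and (L4) gives $\dist(z_0,X)\lesssim\eps$. Thus
\[X=\partial H.\]
Together with (L1) and (L3), this is the description in Theorem~\ref{thm:dyn}\,(1).

In particular, $H$ depends only on $P$, not on the approximating sequence. So does $\Psi$, up to a real translation. By (L1), $g$ is then determined modulo $1$, since $\Psi\circ g=P\circ\Psi$ holds for its holomorphic extension near each non-critical point. By (L1) and (L2), its critical points are determined too.

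If $t=0$, then (L3) gives $c=1$. So $F(\theta,0)=\{1\}$, and for $c=1$ the map $g$ has only one critical point modulo $1$. Hence $1\notin F(\theta,t)$ for $t\neq0$. If $c\neq1$, the map $g$ has two critical points modulo $1$, which are told apart by the landing points of their rays. Since the conjugacy $\xi$ is unique up to a rotation, the difference $t$ of their angles depends only on $P$. \qed

\subsection{Proof of Proposition~\ref{prop:conj}}

We follow Sullivan's pull-back strategy, which Dudko, Lim and Lyubich \cite{DLL} have used for neutral towers of quadratic polynomials. We need it in the following form, see \cite[Appendix~A]{McM}.

\begin{theorem}[McMullen]\label{thm:McM}
Let $P,\wt P$ be rational maps of degree at least two. Let $h_0,h_1$ be quasiconformal homeomorphisms with $\wt P\circ h_1=h_0\circ P$, isotopic relative to the postcritical set of $P$. Then $h_0$ is isotopic, relative to this set, to a quasiconformal conjugacy from $P$ to $\wt P$.
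\end{theorem}

In our case the isotopy comes for free, by the following standard fact.

\begin{lemma}\label{lem:iso}
A quasiconformal map $\varphi$ of $\C$ that fixes a non-trivial continuum $X$ pointwise is isotopic to the identity relative to $X\cup\{\infty\}$.
\end{lemma}

\begin{proof}
Let $A\subset X$ be finite, and surround its points by tiny disjoint disks. Since $X$ is connected, the disks can be joined into a tree by arcs that run outside them, arbitrarily close to $X$. Extend these arcs radially to the centers. Outside the disks $\varphi$ barely moves the edges, and it maps each disk into a disk containing a single point of $A$. So $\varphi$ preserves the homotopy classes of the edges, and is homotopic to the identity relative to $A$.

By Teichmüller's displacement estimate, the tracks of the homotopy can be taken of hyperbolic length in $\widehat\C\setminus A$ bounded in terms of the dilatation alone. Let $A$ increase to a dense subset of $X$. We get a bounded homotopy in each component of $\widehat\C\setminus X$, hence an isotopy relative to $X$ by \cite{EM}. These components are disks, so the isotopy can be made to fix $\infty$.
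\end{proof}

Let $c,\tilde c\in F(\theta,t)$. By Proposition~\ref{prop:angle} we may assume $t\neq0$, and then both polynomials have distinct critical values. Take approximating sequences as in Section~\ref{sub:gen}. Their $\nu$-th terms are $n_\nu$-close for some $n_\nu\to\infty$, so Proposition~\ref{prop:compare} applies. The maps $S$ and $\wt S$ tend to the identity, and $\chi_{n_\nu}$ tends to $\chi=\tilde\xi\circ\xi^{-1}$. After extraction, we obtain a quasiconformal extension $\hat\chi$ of $\chi$ to $\HH$ and a quasiconformal map $h_0$ of $\C$ with
\begin{equation}\label{eq:h0}
h_0(0)=0,\qquad h_0\circ\Psi=\wt\Psi\circ\hat\chi.
\end{equation}
The map $\chi$ conjugates $g$ to $\tilde g$ and matches their critical points. By (L3) and Lindelöf's theorem, $h_0$ sends $1,c,v_1,v_2$ to $1,\tilde c,\tilde v_1,\tilde v_2$.

Up to isomorphism, there is only one connected branched covering of $\C$ of degree three with two given simple critical values. So there is a quasiconformal map $h_1$ of $\C$ with $\wt P\circ h_1=h_0\circ P$. It sends $1$ to $1$ and $c$ to $\tilde c$.

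\begin{assertion}
The maps $h_0$ and $h_1$ agree on $\partial H$.
\end{assertion}

\begin{proof}
Let $I$ be a component of $\R\setminus V$ and let $\tilde I=\chi(I)$. Let $\tau\subset\HH$ be the path that goes up from one end of $I$, then horizontally, then down to the other end. Then $\Psi(\tau)$ is a simple arc joining $v_1$ and $v_2$, and $h_0(\Psi(\tau))$ is a simple arc joining $\tilde v_1$ and $\tilde v_2$.

At most one lift of the latter by $\wt P$ joins the two critical points. Otherwise two lifts would bound a domain whose image is bounded and open with boundary in an arc, which is impossible. By (L3) and Lindelöf's theorem, both $h_1\circ\Psi\circ G_I(\tau)$ and $\wt\Psi\circ\wt G_{\tilde I}\circ\hat\chi(\tau)$ are such lifts. By uniqueness of lifting,
\begin{equation}\label{eq:h1}
h_1\circ\Psi\circ G_I=\wt\Psi\circ\wt G_{\tilde I}\circ\hat\chi\quad\text{on }\HH.
\end{equation}

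Let $z$ be a radial limit of $\Psi$ at a point $x\in g^{-1}(I)$. The curve $G_I(g(x)+iu)$ ends at $x$ non-tangentially, so its image by $\Psi$ tends to $z$. By \eqref{eq:h1}, $h_1(z)$ is a limit of $\wt\Psi$ along a curve ending at $\tilde g^{-1}\circ\chi\circ g(x)=\chi(x)$. By \eqref{eq:h0}, so is $h_0(z)$. Hence $h_0(z)=h_1(z)$. As $I$ varies, these points $z$ are dense in $\partial H$.
\end{proof}

The postcritical set of $P$ on the sphere is $\partial H\cup\{\infty\}$. By Lemma~\ref{lem:iso} and Theorem~\ref{thm:McM}, there is a quasiconformal conjugacy $\varphi$ isotopic to $h_0$ relative to this set. It sends $1$ to $1$ and $c$ to $\tilde c$.

It remains to check that $\varphi(0)=0$. This is clear if $0\in\partial H$. Otherwise $0$ lies in a component $U$ of the interior of $H$. The iterates of $P$ are bounded on $U$ by the maximum principle, so $U$ is contained in a Siegel disk centered at $0$. Then $\varphi(U)=h_0(U)$ is contained in a Siegel disk of $\wt P$, and it contains the fixed points $\varphi(0)$ and $0$. They must be equal. \qed

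\section{The measure in the Brjuno case}\label{sec:measure}

Let $\theta$ be a Brjuno number and let $r(\theta,c)$ be the conformal radius of the Siegel disk. By \cite[Section~3]{Che}, $r$ is continuous in $c$, the measure $\mu=\mu_\theta/2\pi$ is a probability measure with compact support in $\C^*$, and
\begin{equation}\label{eq:pot}
\int\log|c-z|\,d\mu(z)=\log|c|-\log r(\theta,c)+\log r(\theta,\infty).
\end{equation}
In particular $\mu$ has no atoms. We now prove Theorem~\ref{thm:mu}.

\subsection{Bounded type}

In this case $\mu$ is carried by $Z_\theta$, by \cite[Section~5]{Che}. Let $E$ and $E'$ be the unbounded and bounded components of $\C^*\setminus Z_\theta$. We use two facts from \cite{FS}. The curve $Z_\theta$ is the image of the unit circle by a quasiconformal map $w$ of $\C$. The conformal map $\psi_c:\ov\D\to\ov\Delta$ fixing $0$ and $1$ depends continuously on $c\in\ov E$ and holomorphically on $c\in E$.

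Put $A(c)=\psi_c'(0)$ on $\ov E$, and $B(c)=cA(1/c)$ on $\ov{E'}\setminus\{0\}$. Both have modulus $r$. At $c=\gamma(\theta,t)$ we have $B/A=e^{2\pi it}$, by \eqref{eq:sym}. For $a\in E$ and $b\in E'$, let
\[L(a,b)=\int\log\frac{a-z}{b-z}\,d\mu(z),\]
where the logarithm is continuous on $Z_\theta\setminus\{1\}$. The function $e^L$ does not depend on the chosen branch, and it is holomorphic. By \eqref{eq:pot}, it is a constant multiple of $aB(b)/bA(a)$.

Fix $t\in(0,1)$ and write $\gamma(\theta,t)=w(z_0)$. Take $a=w((1+\eps)z_0)$ and $b=w((1-\eps)z_0)$, and let $\eps\to0$. The integrand can be chosen to tend to $0$ on $\gamma(\theta,(0,t))$. It then tends to $\pm2\pi i$ on $\gamma(\theta,(t,1))$, with a sign independent of $t$. It stays bounded, because $w$ is quasisymmetric. By dominated convergence,
\[\mu\big(\gamma(\theta,[0,t])\big)=\pm t+\text{const}\pmod 1.\]
The left side is continuous and increases from $0$ to $1$, so it equals $t$.

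\subsection{All Brjuno numbers}

Let $\theta_\nu$ be obtained from $\theta$ by replacing all partial quotients after the $\nu$-th by $2$. For $c\in\C^*\cup\{\infty\}$, we have $\liminf r(\theta_\nu,c)\geq r(\theta,c)$ by \cite[Lemma~17]{ABC}, and $\limsup r(\theta_\nu,c)\leq r(\theta,c)$ by \cite[Section~2]{Che}. So the potentials \eqref{eq:pot} for $\theta_\nu$ converge pointwise to the one for $\theta$.

On the other hand, $\gamma(\theta_\nu,\cdot)$ converges uniformly to $\gamma(\theta,\cdot)$ by Theorem~\ref{thm:main}. By the bounded type case, the same potentials converge in $L^1_{\mathrm{loc}}$ to $\int_\T\log|c-\gamma(\theta,t)|\,dt$. The two limits agree almost everywhere, so they have the same Laplacian. \qed

\end{document}
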